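# Immersed Boundary Approximations to Three-Dimensional Navier–Stokes Flow with a Moving Elastic Membrane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Convergence of Peskin's immersed boundary method is established for a closed elastic membrane moving in a three-dimensional incompressible Navier–Stokes fluid. The scheme is fully discrete, the width of the regularized delta function is proportional to the grid size $h$, and the markers may be arbitrarily dense. On every finite time interval on which the exact solution is piecewise smooth, the velocity error in $L^2$ and the membrane error in $H^1$ are $O(h^{1/2})$. Explicit and semi-implicit time stepping are both covered. The proof uses an intermediate problem with an $L^2$ source, a Lipschitz truncation of the computed membrane, and a correction of the relative energy.

*Mathematics Subject Classification:* 65M12, 65M15, 74F10, 76D05.

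*Keywords:* immersed boundary method, convergence, Dirac surface source, Lipschitz truncation.

## 1. Introduction

We study the immersed boundary (IB) method for an elastic surface carried by a viscous fluid. Let $\Omega=\mathbb R^3/\mathbb Z^3$, and let the reference configuration $\mathcal M\subset\mathbb R^3$ be a smooth, closed, connected surface. The velocity $u$, the pressure $p$ and the membrane position $X:\mathcal M\times[0,T]\to\mathbb R^3$ satisfy

$$\partial_tu+u\cdot\nabla u-\mu\Delta u+\nabla p=f+\int_{\mathcal M}F(s,t)\,\delta(x-X(s,t))\,ds,\qquad \operatorname{div}u=0,\tag{1.1}$$

$$\partial_tX=u(X,t),\qquad F=\operatorname{div}_s\partial_qW(s,\nabla_sX).\tag{1.2}$$

Here $\mu>0$, $f$ is a body force, and $W(s,q)$ is a convex energy density, for instance the Hookean density $\frac12|q|^2$.

Our main result, Theorem 2, is the estimate

$$\max_{t^n\le T}\Big(\|u(t^n)-Ju_h^n\|_{L^2(\Omega)}+\|X(t^n)-X_h^n\|_{H^1(\mathcal M)}\Big)\le Ch^{1/2},$$

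where $J$ is interpolation with the regularized delta function. It requires no smallness of $T$ or of the solution, no lower bound on the marker spacing, and no added stabilization.

The IB method was designed to compute flow around heart valves [12] and is now a standard tool in biological fluid dynamics [13]. The fluid is represented on a fixed grid and the structure by moving markers. The two communicate only through a regularized delta function.

Published convergence results concern simplified problems. Mori [10] treated the stationary planar Stokes equations with a prescribed force, together with a small-amplitude dynamic model. Liu and Mori [7] derived $L^p$ estimates for the stationary problem, and Saito and Sugitani [14] analyzed a finite element version. Energy stability is studied in [2, 11]. Tong [16] estimated the regularization error for a moving string in planar Stokes flow, without spatial discretization. Milewski and Peskin [9] proved convergence for a particle in a planar Navier–Stokes fluid when the delta function has fixed width. They record that convergence for the fully coupled singular equations is unproved. For well-posedness of related continuous models, see [5, 17].

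We know of no convergence proof for the IB approximation of (1.1)–(1.2). Our starting point is the approach of Masri, Shen and Riviere [8] to Dirac line sources, which builds on Scott [15] and Houston and Wihler [6]. The exact solution is too rough for a consistency argument, so the scheme is compared with an intermediate problem that has an $L^2$ source and an $H^2$ solution of controlled size. Here that source must follow the computed membrane. Moving the jump of the velocity gradient inside a relative energy is an idea of Fischer and Hensel [4]. We carry it out with cone-supported kernels of the type used in Sobolev's integral representation.

Two further obstacles arise in three dimensions. First, an $H^1$ error of size $h^{1/2}$ allows the computed surface to fold and form spikes. We therefore use a Lipschitz truncation in the sense of Acerbi and Fusco [1], constructed so that it depends Lipschitz continuously on its argument. Second, such an error allows a patch of area $h$ to collapse into one grid cell. A direct estimate of the squared error $E$ then gives only $E'\le C(h+E+E^2/h)$, which is useful only for short times. We remove the last term by correcting the energy and averaging the correction over about $|\log h|$ scales.

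Section 2 gives the weak formulation and Section 3 the scheme. The intermediate problem is constructed in Section 4. Section 5 contains the estimates on the computed membrane, and Section 6 the error estimate.

## 2. Weak formulation

Let $(\cdot,\cdot)$ be the inner product of $L^2(\Omega)$. For $g\in H^1(\mathcal M)^3$ and $v\in H^1(\Omega)^3$, the force law and the momentum equation read

$$\int_{\mathcal M}F\cdot g=-\int_{\mathcal M}\partial_qW(s,\nabla_sX):\nabla_sg,\tag{2.1}$$

$$(\partial_tu+u\cdot\nabla u-f,v)+(\mu\nabla u-p\,\mathrm{Id},\nabla v)=\int_{\mathcal M}F\cdot v(X).\tag{2.2}$$

We assume that a solution with the following regularity is given.

**A.1.** The functions $X$ and $F$ are smooth on $\mathcal M\times[0,T]$. Each $X(\cdot,t)$ embeds $\mathcal M$ in $\Omega$, with image $\Gamma(t)$. The velocity is continuous, and $u,p,f$ are smooth in $(x,t)$ up to $\Gamma(t)$ from either side.

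Let $\nu$ be a unit normal. For some $r_0\le\frac12$, the map $\Xi_t(s,r)=X(s,t)+r\nu(s,t)$, $|r|\le r_0$, gives coordinates near $\Gamma(t)$. Brackets denote the limit from $r>0$ minus the limit from $r<0$. If $dA$ is the area element of $\Gamma(t)$, then (2.2) gives

$$[\mu\nabla u-p\,\mathrm{Id}]\,\nu\,dA=-F\,ds.\tag{2.3}$$

Since $u$ is continuous and divergence free, $[\nabla u]=[\partial_\nu u]\otimes\nu$ and $[\partial_\nu u]\cdot\nu=0$. Extend $\beta=\frac12[\partial_\nu u]\times\nu$ and $\gamma=[p]$ smoothly, with support in $|r|\le r_0/2$. Then

$$u=u_*+\operatorname{curl}(\beta r_+^2),\qquad p=p_*+\gamma\mathbf 1_{r>0},\tag{2.4}$$

where $\nabla u_*$ and $p_*$ have no jump. Hence $u_*\in W^{2,\infty}$ and $p_*\in W^{1,\infty}$, uniformly in $t$. Moreover $\operatorname{div}u_*=0$ and $u_*(X)=\partial_tX$.

A displacement $d:\mathcal M\to\mathbb R^3$ is called *admissible* if $\|d\|_{W^{1,\infty}}\le\eta$, where $\eta>0$ is small and depends only on the exact geometry. For $Y=X(t)+d$, the map $(s,r)\mapsto Y(s)+r\nu(s,t)$ is then uniformly bi-Lipschitz. Consequently,

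$$\|v(Y)\|_{L^4(\mathcal M)}\le C\|v\|_{H^1(\Omega)},\qquad |\{s:Y(s)\in B(x,\ell)\}|\le C\ell^2.\tag{2.5}$$

## 3. Numerical approximations

### 3.1. Fluid discretization

Let $1/h$ be an integer and $\Omega_h=h\mathbb Z^3/\mathbb Z^3$. Denote by $\partial_j^+$, $D_j$ and $\Delta_h$ the forward difference, the centered difference and the seven-point Laplacian. For grid functions set

$$(v,w)_h=h^3\sum_{\Omega_h}v\cdot w,\quad \|v\|_0^2=(v,v)_h,\quad |v|_1^2=\sum_j\|\partial_j^+v\|_0^2,\quad \|v\|_1^2=\|v\|_0^2+|v|_1^2.$$

We write $|v|_{1,B}$ when the sum is restricted to a ball $B$.

Convection is discretized as in [13], by $N_h(v,w)=\frac12\sum_j(v_jD_jw+D_j(v_jw))$. The operator $N_h(v,\cdot)$ is skew-symmetric. If $D\cdot v=0$, then, with $x_j^\pm$ the two neighbors of $x$ in direction $j$,

$$N_h(v,w)(x)=\tfrac14\sum_j\Big((v_j(x)+v_j(x_j^+))\,\partial_j^+w(x)+(v_j(x)+v_j(x_j^-))\,\partial_j^+w(x_j^-)\Big).\tag{3.1}$$

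Let $\phi$ be Lipschitz and compactly supported, with

$$\sum_{j\in\mathbb Z}\phi(r-j)=1,\qquad \sum_{j\in\mathbb Z}(r-j)\phi(r-j)=0\qquad\text{for all } r.\tag{3.2}$$

Peskin's four-point function is an example. Define

$$\delta_h(x)=h^{-3}\prod_i\phi(x_i/h),\qquad Jv(x)=h^3\sum_{x'\in h\mathbb Z^3}v(x')\,\delta_h(x-x').$$

Let $A_j$ be the mean over the centered segment of length $2h$ in direction $j$, so that $D_j=\partial_jA_j$, and put $A=A_1A_2A_3$. For a vector field $U$, let $(\Pi U)_i$ be the grid values of $A\prod_{j\ne i}A_jU_i$. Then $D\cdot\Pi U=A^2\operatorname{div}U$.

**Lemma 1.** (i) *We have $\|Jv\|_{L^2}\le C\|v\|_0$ and $\|Jv\|_{H^1}+h^{1/2}\|Jv\|_{L^\infty}\le C\|v\|_1$. For $h\le\ell\le1$,*

$$h^{3/2}\|\nabla Jv\|_{L^\infty(B(x,\ell))}+h^{1/2}\operatorname*{osc}_{B(x,\ell)}Jv\le C|v|_{1,B(x,C\ell)}.\tag{3.3}$$

(ii) *We have $\|\Pi U\|_0\le C\|U\|_{L^2}$. The value $J\Pi U(x)$ depends only on $U$ in $B(x,Ch)$. For $m\in\{0,1\}$ and $l\in\{1,2\}$,*

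$$\|J\Pi U-U\|_{W^{m,\infty}}\le Ch^{l-m}\|U\|_{W^{l,\infty}}.$$

(iii) *If $D\cdot v=0$ and $\operatorname{div}V=0$, then*

$$\begin{aligned}&\big|(\Pi\psi+N_h(\Pi V,\Pi V')-\mu\Delta_h\Pi U,v)_h-(\psi+V\cdot\nabla V'-\mu\Delta U+\nabla P,Jv)\big|\\&\qquad\le Ch\big(\|\psi\|_{L^2}+\|V\|_{W^{1,\infty}}\|V'\|_{W^{1,\infty}}+\|U\|_{H^2}+\|P\|_{H^1}\big)\|v\|_1.\end{aligned}$$

*Proof.* (i) The $L^2$ bound follows from the bounded overlap of the stencils. Let $m_v(x)$ be the largest difference quotient of $v$ within distance $Ch$ of $x$. Then

$$m_v(x)\le Ch^{-3/2}|v|_{1,B(x,Ch)},\qquad \|m_v\|_{L^2(B(x,\ell))}\le C|v|_{1,B(x,C\ell)}.$$

Since $J$ reproduces constants, $|\nabla Jv|\le Cm_v$. This gives the gradient bounds. On a ball $B$, the value $Jv(x')$ differs from the mean of $Jv$ by at most $C\int_B|\nabla Jv(y)|\,|x'-y|^{-2}dy$. Use the maximum bound where $|x'-y|\le h$ and the Cauchy–Schwarz inequality elsewhere. This proves (3.3), and $\ell=1$ gives the bound on $\|Jv\|_{L^\infty}$.

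(ii) The kernels of $\Pi$ are even probability densities, bounded by $Ch^{-3}$ and supported in $B(0,Ch)$. This gives the first two claims. By (3.2), $J\Pi$ reproduces affine fields, and Taylor's formula gives the third.

(iii) Call $\mathcal A$ an *average* if it is $A$ followed by convolution with a probability measure supported in $B(0,Ch)$. The grid translates of its kernel, multiplied by $h^3$, form a partition of unity. Thus $(\mathcal A\psi,v)_h=(\psi,\tilde v)$, where $\tilde v(x)$ is a convex combination of nearby values of $v$. Since $|\tilde v-Jv|\le Chm_v$,

$$|(\mathcal A\psi,v)_h-(\psi,Jv)|\le Ch\|\psi\|_{L^2}|v|_1.$$

The terms $(\Pi\psi)_i$, the second differences of $(\Pi U)_i$, and $D_iAP$ are averages of $\psi_i$, $\partial_j^2U_i$ and $\partial_iP$, respectively. Also $(DAP,v)_h=0$. Finally, each product in (3.1) equals an average of $V_j\partial_jV'$ up to an error $Ch\|V\|_{W^{1,\infty}}\|V'\|_{W^{1,\infty}}$. Summing these contributions proves (iii). ∎

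### 3.2. Membrane discretization and time stepping

Take a shape-regular triangulation with vertices $s_j\in\mathcal M$ and triangles of diameter at most $C_{\mathcal M}h$, where $C_{\mathcal M}$ is any fixed number. Lift it to $\mathcal M$ by the closest point projection [3]. Let $\mathbb X_h$ be the space of lifted, continuous, piecewise linear maps into $\mathbb R^3$. Denote the hat functions by $\varphi_j$ and the nodal interpolant by $I$. On each triangle $K$,

$$|\nabla_sg|\simeq(\operatorname{diam}K)^{-1}\max_{s_i,s_j\in K}|g(s_i)-g(s_j)|,\qquad g\in\mathbb X_h.\tag{3.4}$$

For smooth $g$, we have $\|g-Ig\|_{W^{1,\infty}}\le Ch\|g\|_{C^2}$.

The discrete elastic energy is $\int_{\mathcal M}W_h(s,\nabla_sX_h)$. We omit the argument $s$ and write

$$\Sigma_h=\partial_qW_h,\qquad W_h(q|a)=W_h(q)-W_h(a)-\Sigma_h(a):(q-a).$$

**A.2.** Uniformly in $s$ and $h$, the function $W_h$ is convex and $\Sigma_h$ is Lipschitz in $q$. For $a=\nabla_sX(s,t)$ and every $q$,

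$$W_h(q|a)\ge c|q-a|^2,\qquad |\Sigma_h(a)-\partial_qW(a)|\le Ch^2,$$

$$|\Sigma_h(q)-\Sigma_h(a)-\partial_q^2W_h(a)(q-a)|\le C|q-a|^2.$$

This holds with $W_h=W$ if $W$ is uniformly convex with bounded second and third derivatives in $q$. It also holds for the Hookean energy evaluated on the flat triangles, whose coefficients differ from the exact ones by $O(h^2)$ [3].

Let $t^n=n\tau$. The markers are $X_j^n=X_h^n(s_j)$, and the forces on them are $F_j^n=-\int_{\mathcal M}\Sigma_h(\nabla_sX_h^n)\nabla_s\varphi_j$. Starting from $u_h^0=\Pi u(0)$ and $X_h^0=IX(0)$, and with $\delta_h$ periodized, the scheme is

$$\frac{u_h^{n+1}-u_h^n}{\tau}+N_h(u_h^n,u_h^{n+\iota})-\mu\Delta_hu_h^{n+1}+Dp_h^{n+1}=\Pi f(t^n)+\sum_jF_j^{n+\iota}\delta_h(X_j^n-\cdot),\tag{3.5}$$

$$D\cdot u_h^{n+1}=0,\qquad X_j^{n+1}=X_j^n+\tau Ju_h^{n+1}(X_j^n).\tag{3.6}$$

The choice $\iota=0$ is the classical scheme with explicit forces. The choice $\iota=1$ treats the forces implicitly, as in [11]. In both cases $u_h^{n+1}$ solves a continuous, strongly monotone equation on $\{v:D\cdot v=0\}$, so it exists and is unique.

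Below, $C$ may depend on the exact solution, $T$, $\mu$, $\phi$, $C_{\mathcal M}$, the shape regularity and the constants in A.2. We fix a smooth nondecreasing function $\vartheta$ that vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$.

## 4. The intermediate problem

We replace the Dirac source by an $L^2$ source adapted to a Lipschitz surface $Y$. The jump of $\nabla u$ is smoothed and placed a few cells away from $Y$, so that markers near $Y$ see only the regular field $u_*$.

**Theorem 1.** *Fix $C_*>0$ and let $h$ be small. For each $t$ and each admissible $d$ there are a divergence-free field $U=U[t,d]$ and a function $P$ such that, with $Y=X(t)+d$,*

$$U=u_*(t)\quad\text{within distance }C_*h\text{ of }Y(\mathcal M),\tag{4.1}$$

$$\|U\|_{W^{1,\infty}}+h^{1/2}\big(\|U\|_{H^2}+\|P\|_{H^1}\big)\le C,\qquad\|U-u(t)\|_{L^2}\le C(\|d\|_{L^2}+h).\tag{4.2}$$

*The source $F_h=\partial_tu+u\cdot\nabla u-f-\mu\Delta U+\nabla P\in L^2(\Omega)^3$ satisfies*

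$$\Big|(F_h,v)-\int_{\mathcal M}F\cdot v(Y)\Big|\le C(\|d\|_{H^1}+h^{1/2})\|v\|_{H^1}.\tag{4.3}$$

*If $d'$ is also admissible, then*

$$\|U[t,d]-U[t,d']\|_{L^2}\le C\|d-d'\|_{L^{3/2}}.\tag{4.4}$$

*For $0<\tau\le\min(h,t)$, the field $R=\tau^{-1}(U[t,d]-U[t-\tau,d])-\partial_tu(t)$ satisfies*

$$\|R\|_{L^2}\le C,\qquad\|R\|_{H^{-1}}\le C(\|d\|_{L^2}+h^{1/2}).\tag{4.5}$$

*The constants may depend on $C_*$.*

The construction is local. Choose finitely many charts, each identifying part of $\mathcal M$ with the disc $|\sigma|\le4$, and a smooth partition of unity $\pi_\alpha$ supported in the open unit discs. Extend $\pi_\alpha$ along normals, and put $\beta_\alpha=\pi_\alpha\beta$ and $\gamma_\alpha=\pi_\alpha\gamma$. In one chart, write $y=(\sigma,r)$ and $Q=\{|\sigma|<1,\ |r|<r_0\}$.

Let $z(\sigma)$ be $\Xi_t^{-1}(Y(\sigma))-(\sigma,0)$ multiplied by a fixed cutoff that equals $1$ for $|\sigma|\le2$ and $0$ for $|\sigma|\ge3$. Set $Z(\sigma)=(\sigma,0)+z(\sigma)$. The value $z(\sigma)$ is a smooth function of $(\sigma,t,d(\sigma))$ that vanishes when $d(\sigma)=0$. Hence, for small $\eta$,

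$$\|z\|_{L^\infty}\le\tfrac18,\qquad\operatorname{Lip}z\le\tfrac18.\tag{4.6}$$

Let $\varepsilon$ be a fixed multiple of $h$, chosen below. A smooth kernel $k$ has *order $j$* if it is supported in $\mathcal C=\{r\ge\varepsilon,\ |\sigma|\le r/2\}$ and $|k|\le Cr^{-j}$. Define

$$\mathcal P_k\psi(y)=\int_{\mathbb R^2}k(y-Z(s))\,\psi(s)\,ds.$$

**Lemma 2.** *Assume (4.6) and let $k$ have order $j$. Then $\mathcal P_k\psi$ vanishes within distance $\varepsilon/2$ of $Z(\mathbb R^2)$. If $j\le2$, then*

$$\|\mathcal P_k1\|_{L^\infty(Q)}\le C,\qquad\|\mathcal P_k\psi\|_{L^2(Q)}\le C\|\psi\|_{L^{3/2}}.$$

*If $j=3$, then $\|\mathcal P_k1\|_{L^2(Q)}\le C\varepsilon^{-1/2}$. For the tangential directions $i=1,2$,*

$$\partial_i\mathcal P_k1=-\sum_{l=1}^3\partial_l\mathcal P_k(\partial_iz_l).\tag{4.7}$$

*Proof.* Fix $y=(\sigma,r)$, and let $E_y=\{s:y-Z(s)\in\mathcal C\}$ and $\lambda(s)=r-z_3(s)$. Suppose $s\in E_y$ and $|y-Z(s')|\le\varepsilon/2$. Then $z_3(s')-z_3(s)\ge\lambda(s)/2$, while $\frac78|s-s'|\le\lambda(s)$. This contradicts (4.6) and proves the first claim.

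If $s,s'\in E_y$, then

$$\tfrac78|s-s'|\le\tfrac12(\lambda(s)+\lambda(s')),\qquad|\lambda(s)-\lambda(s')|\le\tfrac1{14}(\lambda(s)+\lambda(s')).$$

So the values of $\lambda$ on $E_y$ are comparable, and $|E_y|\le C\lambda^2$. For $y\in Q$ we also have $\lambda\le1$ and $|s|\le2$ on $E_y$. For $j\le2$ the maximum bound follows, and Hölder's inequality gives

$$|\mathcal P_k\psi(y)|^2\le C\|\psi\|_{L^{3/2}}^{1/2}\int_{E_y}\lambda^{-8/3}|\psi|^{3/2}.$$

Integrate in $y$ and use $\int_{\mathcal C\cap\{r\le1\}}r^{-8/3}\le C$. For $j=3$, use $|\mathcal P_k1|^2\le C\int_{E_y}\lambda^{-4}$ and $\int_{\mathcal C}r^{-4}\le C/\varepsilon$. Finally, (4.7) states that the integral of $\partial_{s_i}(k(y-Z(s)))$ is zero. ∎

*Proof of Theorem 1.* Take $\zeta\in C_c^\infty(\{|\sigma|<\frac12\})$ with integral one, and define

$$\zeta_r(\sigma)=r^{-2}\zeta(\sigma/r),\quad\kappa(r)=r^2\vartheta(r/\varepsilon),\quad G=\kappa\zeta_r,\quad\Theta=\mathcal P_G1,\quad\chi=\Theta-r_+^2.$$

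Summing over the charts, set

$$U=u_*+\sum_\alpha\operatorname{curl}(\beta_\alpha\Theta_\alpha),\qquad P=p_*+\tfrac12\sum_\alpha\gamma_\alpha\partial_r^2\Theta_\alpha.$$

By (2.4), $U-u=\sum_\alpha\operatorname{curl}(\beta_\alpha\chi_\alpha)$ and $P-p=\frac12\sum_\alpha\gamma_\alpha\partial_r^2\chi_\alpha$.

*Step 1: Bounds on $U$ and $P$.* The kernel $\nabla^jG$ has order $j$. Lemma 2 gives the first part of (4.2), and it gives (4.1) once $\varepsilon/h$ is fixed large enough.

Condition (4.6) is convex in $z$. Differentiating $\Theta$ along the segment between two such maps yields

$$\|\Theta[z]-\Theta[z']\|_{H^1(Q)}\le C\|z-z'\|_{L^{3/2}},\tag{4.8}$$

which proves (4.4). Since $\Theta[0]=\kappa$, estimate (4.8) and identity (4.7) with $k=\nabla G$ give

$$\|\chi\|_{H^1(Q)}\le C(\|d\|_{L^2}+h),\qquad\|\nabla_\sigma\nabla\chi\|_{L^2(Q)}\le C\|d\|_{H^1}.\tag{4.9}$$

This completes (4.2).

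*Step 2: The source.* In this step $\approx$ means equality up to the right side of (4.3). We may take $v$ smooth. Put $S_\alpha=2\mu(\nabla r\times\beta_\alpha)\otimes\nabla r-\gamma_\alpha\mathrm{Id}$. The chain rule and (4.9) give

$$(\mu\nabla(U-u)-(P-p)\mathrm{Id},\nabla v)\approx\tfrac12\sum_\alpha\int\partial_r^2\chi_\alpha\,S_\alpha:\nabla v\,dx.\tag{4.10}$$

In one chart, with $\mathcal F=-|\det\nabla\Xi_t|\,S_\alpha\nabla r$,

$$S_\alpha:\nabla v\,dx=\Big(-\partial_r(\mathcal F\cdot v)+\sum_{i=1,2}\partial_i(\mathcal F_i\cdot v)+\mathcal F_0\cdot v\Big)dy.$$

All coefficients are smooth and compactly supported in $Q$. By (2.3), $\mathcal F(\sigma,0)\,d\sigma=\pi_\alpha F\,ds$. Integration by parts gives

$$\int\partial_r^2\chi\,\partial_i(\mathcal F_i\cdot v)=\int\partial_i\partial_r\chi\,\partial_r(\mathcal F_i\cdot v),\qquad\int\partial_r^2\chi\,\mathcal F_0\cdot v=-\int\partial_r\chi\,\partial_r(\mathcal F_0\cdot v).$$

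Both are $\approx0$ by (4.9). With $\psi=\mathcal F\cdot v$, the remaining term is

$$\tfrac12\int\partial_r^3\Theta\,\psi\,dy-\int_{\mathcal M}\pi_\alpha F\cdot v(X).$$

Since $\partial_r\zeta_r=-\operatorname{div}_\sigma(\sigma\zeta_r/r)$, Leibniz's rule gives $\frac12\partial_r^3G=\omega+\operatorname{div}_\sigma H$, where

$$\omega=\tfrac12\kappa'''\zeta_r,\qquad H=-\tfrac12\sum_{l=1}^3\binom3l\kappa^{(3-l)}\partial_r^{l-1}(\sigma\zeta_r/r).$$

The kernel $H$ has order $2$. By (4.7), one integration by parts and Lemma 2, its contribution is $\approx0$.

The kernel $\omega$ is supported in $|y|\le3\varepsilon$, with $\int\omega=1$ and $\int|\omega|\le C$. Apply the trace inequality $\|\psi'(Z)\|_{L^2}^2\le C\|\psi'\|_{L^2}\|\psi'\|_{H^1}$ to $\psi'=\psi(\cdot+y)-\psi$. It shows that $\|\psi(Z+y)-\psi(Z)\|_{L^2}\le C|y|^{1/2}\|\psi\|_{H^1}$. Therefore

$$\int(\mathcal P_\omega1)\,\psi\,dy\approx\int_{\mathbb R^2}\psi(Z(\sigma))\,d\sigma\approx\int_{\mathcal M}\pi_\alpha F\cdot v(Y).$$

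The last step uses $|\mathcal F(Z(\sigma))-\mathcal F(\sigma,0)|\le C|d(\sigma)|$ and (2.5). Thus (4.10) is $\approx\int_{\mathcal M}F\cdot(v(Y)-v(X))$. Adding (2.2) proves (4.3).

*Step 3: Dependence on time.* The field $\partial_tu$ is bounded and piecewise Lipschitz, and the interface sweeps a volume $O(\tau)$ in time $\tau$. Hence $\tau^{-1}(u(t)-u(t-\tau))-\partial_tu(t)$ is $O(\tau^{1/2})$ in $L^2$.

For fixed $d$, the map $z$ changes by at most $C\tau|d|$. By (4.8), this contributes at most $C\|d\|_{L^2}$ to $\|R\|_{L^2}$. Finally, for fixed $\chi$ and $m=0,1$,

$$\|\partial_t\operatorname{curl}(\beta_\alpha\,\chi\circ\Xi_t^{-1})\|_{H^{m-1}}\le C\|\chi\|_{H^{m+1}(Q)}.$$

Together with (4.9) and $\|\chi\|_{H^2(Q)}\le C$, this proves (4.5). ∎

## 5. Estimates on the computed membrane

Balls in $\mathcal M$ are intersections of $\mathcal M$ with Euclidean balls. Fix $r_1>0$ so small that balls of radius at most $3r_1$ are uniformly bi-Lipschitz images of discs. Let $o(e;s,r)$ be the mean of $|e-e_B|$ over $B=B(s,r)$, where $e_B$ is the mean of $e$. The maximal operator $M$ on $\mathcal M$ is bounded on $L^{3/2}$ and $L^2$.

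For $0<\delta\le r_1$, let $R_\delta e(s)$ be the mean of $e(s')$ with weight $1-\vartheta(2|s-s'|/\delta)$, and put $R_0e=e$. The kernel of $R_\delta$ is bounded by $C\delta^{-2}$. Its derivatives in $s$ and $\delta$ are bounded by $C\delta^{-3}$ and have integral zero. With the Sobolev–Poincaré inequality in two dimensions, we obtain

$$\delta\big(|\nabla_sR_\delta e|+|\partial_\delta R_\delta e|\big)(s)\le C\,o(e;s,\delta)\le C\min\{\delta M(\nabla_se)(s),\ \|\nabla_se\|_{L^2}\},\tag{5.1}$$

$$\|e-R_\delta e\|_{L^2(B(s,\delta))}\le C\|\nabla_se\|_{L^1(B(s,2\delta))},\qquad\|e-R_\delta e\|_{L^2}\le C\delta\|\nabla_se\|_{L^2}.\tag{5.2}$$

### 5.1. Lipschitz truncation

**Lemma 3.** *There is $\eta'>0$ such that, to each Lipschitz map $e:\mathcal M\to\mathbb R^3$ with $\|e\|_{H^1}\le\eta'$, one can assign an admissible displacement $\mathcal Te$ satisfying*

$$|\{\mathcal Te\ne e\}|+\|\mathcal Te\|_{H^1}^2\le C\|e\|_{H^1}^2,\qquad\|\mathcal Te-\mathcal Te'\|_{L^{3/2}}\le C\|e-e'\|_{L^{3/2}}.$$

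*Proof.* For a small $\theta>0$, define

$$\rho(s)=\sup_{s'\in\mathcal M,\ 0<r\le r_1}\Big(\min\{\theta^{-1}o(e;s',r),\,3r\}-r-|s-s'|\Big)_+,\qquad\mathcal Te(s)=R_{\rho(s)}e(s).$$

The constants in this proof do not depend on $\theta$. The function $\rho$ is $1$-Lipschitz. By (5.1), $\rho\le r_1$ if $\eta'/\theta$ is small. Choosing $s'=s$ shows that

$$o(e;s,r)\le3\theta r\qquad\text{for }\rho(s)/2<r\le r_1.\tag{5.3}$$

The map $\mathcal Te$ is a composition of Lipschitz maps. On $\{\rho>0\}$, (5.1) and (5.3) give $|\nabla_s\mathcal Te|\le C\theta$. Almost everywhere on $\{\rho=0\}$ we have $\nabla_s\mathcal Te=\nabla_se$, and letting $r\to0$ in (5.3) gives the same bound.

A term in the supremum is positive only if $|s-s'|<2r$ and $o(e;s',r)>\theta r$. In that case $M(\nabla_se)(s)\ge c\theta$. Hence $|\{\rho>0\}|\le C\theta^{-2}\|\nabla_se\|_{L^2}^2$, and so $\|\nabla_s\mathcal Te\|_{L^2}\le C\|\nabla_se\|_{L^2}$.

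Let $\rho'$ correspond to $e'$. Only balls with $|s-s'|<2r$ matter, so $|\rho-\rho'|\le C\theta^{-1}M(e-e')$. At a point where, say, $\rho\le\rho'$, (5.1) and (5.3) give

$$|\mathcal Te-\mathcal Te'|\le|R_\rho e-R_{\rho'}e|+|R_{\rho'}(e-e')|\le C\theta(\rho'-\rho)+CM(e-e')\le CM(e-e').$$

This proves the $L^{3/2}$ estimate. Taking $e'=0$ gives $\|\mathcal Te\|_{L^2}\le C\|e\|_{L^2}$. Finally, $\|\mathcal Te\|_{W^{1,\infty}}\le C(\theta+\eta')\le\eta$ if we fix first $\theta$ and then $\eta'$. ∎

### 5.2. Interpolation at the markers

Fix $t$ and $\Lambda\ge1$, and let

$$e\in\mathbb X_h,\qquad\|e\|_{H^1}^2\le\Lambda h.\tag{5.4}$$

From now on $h$ is small depending on $\Lambda$, but **the constants $C$ do not depend on $\Lambda$**. For a grid function $v$, put

$$X_h=IX(t)+e,\qquad Y=X(t)+\mathcal Te,\qquad g_v=I[Jv(X_h)].$$

The *markers of $s$* are the values of $X_h$ at the three vertices of the triangle containing $s$. The value $g_v(s)$ is a convex combination of the values of $Jv$ at these markers. In particular, $\|g_v\|_{L^\infty}\le Ch^{-1/2}\|v\|_1$.

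Suppose that $Y'-X(t)$ is admissible and that, for every $s$ in a set $\mathcal N$, the markers of $s$ lie within distance $\ell\in[h,1]$ of $Y'(s)$. Then (3.3) and the second part of (2.5) give

$$\|g_v-Jv(Y')\|_{L^2(\mathcal N)}^2\le Ch^{-1}\int_{\mathcal M}|v|_{1,B(Y'(s),C\ell)}^2\,ds\le C\ell^2h^{-1}|v|_1^2.\tag{5.5}$$

Define the exceptional set $\mathcal B=\{\mathcal Te\ne e\}\cup\{|\nabla_se|>1\}$. By (3.4), for almost every $s\notin\mathcal B$ the markers of $s$ lie within $C_0h$ of $Y(s)$. Here $C_0$ depends only on $X$ and the constants of the triangulation. Lemma 3 and (5.5) give

$$|\mathcal B|\le C\|e\|_{H^1}^2,\qquad\|g_v-Jv(Y)\|_{L^2(\mathcal M\setminus\mathcal B)}\le Ch^{1/2}|v|_1.\tag{5.6}$$

Let $U=U[t,\mathcal Te]$. We fix $C_*$ in Theorem 1 so that $J\Pi(U-u_*)$ vanishes within distance $C_0h$ of $Y(\mathcal M)$.

**Lemma 4.** *Under (5.4),*

$$\|g_v\|_{L^{3/2}}\le C\|v\|_1,\qquad\|g_v\|_{L^2}+h\|\nabla_sg_v\|_{L^2}\le C\Lambda^{1/2}\|v\|_1,\tag{5.7}$$

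$$\|g_{\Pi U}-I\partial_tX(t)\|_{H^1}\le C(\|e\|_{H^1}+h).\tag{5.8}$$

*Proof.* By (5.6) and (2.5), $\|g_v\|_{L^2(\mathcal M\setminus\mathcal B)}\le C\|v\|_1$. On $\mathcal B$ we have $\|g_v\|_{L^m(\mathcal B)}\le C(\Lambda h)^{1/m}h^{-1/2}\|v\|_1$. Taking $m=3/2$ and $m=2$ gives the two Lebesgue bounds.

For a Lipschitz field $\psi$, (3.4) implies on each triangle

$$|\nabla_sI[\psi(X_h)]|\le C\operatorname{Lip}(\psi)\,(1+|\nabla_se|),\tag{5.9}$$

where the Lipschitz constant is taken on the convex hull of the markers. Take $\psi=Jv$ and use (3.3). The integral of $|\nabla_sg_v|^2$ over $\mathcal M\setminus\mathcal B$ is at most $Ch^{-1}|v|_1^2$, as in (5.5). The integral over $\mathcal B$ is at most $Ch^{-3}\Lambda h\,|v|_1^2$. This proves (5.7).

For (5.8), write the difference as

$$I[J\Pi(U-u_*)(X_h)]+I[(J\Pi u_*-u_*)(X_h)]+I[u_*(X_h)-u_*(X)].$$

The first term and its gradient vanish almost everywhere outside $\mathcal B$. By (4.2), Lemma 1(ii) and (5.9), its squared $H^1$ norm is at most $C\int_{\mathcal B}(1+|\nabla_se|^2)\le C\|e\|_{H^1}^2$. The second term is $O(h)$ in $H^1$, by Lemma 1(ii) and (5.9).

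The nodal values of the third term are bounded by $C|e(s_j)|$. Since $u_*\in W^{2,\infty}$, their differences are bounded by $C|e(s_i)-e(s_j)|+C|e(s_j)|\,|s_i-s_j|$. By (3.4) and equivalence of norms on each triangle, its $H^1$ norm is at most $C\|e\|_{H^1}$. ∎

### 5.3. Correction of the force

The direct bound for $\int_{\mathcal B}F\cdot g_v$ is $C\Lambda^{1/2}\|e\|_{H^1}\|v\|_1$. It would put $\Lambda$ into the Gronwall constant. We avoid this by subtracting a force that is the derivative of a small functional.

Let $\mathcal D$ be the set of dyadic numbers $\delta\in[h^{9/20},h^{2/5}]$. Its cardinality is $L\simeq|\log h|$. Define

$$\Phi(x)=\vartheta(h^{-1/2}|x|)\,x,\qquad d_\delta=e-R_\delta e,\qquad\mathcal G(t,e)=\frac1L\sum_{\delta\in\mathcal D}\int_{\mathcal M}F(t)\cdot\Phi(d_\delta).$$

The derivative of $\mathcal G$ with respect to $e$ is represented in $L^2(\mathcal M)$ by

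$$F_c=\frac1L\sum_{\delta\in\mathcal D}(F_\delta-R_\delta^*F_\delta),\qquad F_\delta=\nabla\Phi(d_\delta)^{\mathsf T}F.$$

**Lemma 5.** *For all $e,g\in H^1(\mathcal M)^3$,*

$$|\mathcal G|+|\partial_t\mathcal G|\le Ch^{3/10}\|\nabla_se\|_{L^2}^2,\qquad\Big|\mathcal G(t,e+g)-\mathcal G(t,e)-\int_{\mathcal M}F_c\cdot g\Big|\le Ch^{-1/2}\|g\|_{L^2}^2.\tag{5.10}$$

*Under (5.4), we have $\|F_c\|_{L^{4/3}}\le h^{1/2}$ and*

$$\Big|\int_{\mathcal M}(F-F_c)\cdot g_v-\int_{\mathcal M}F\cdot Jv(Y)\Big|\le C(\|e\|_{H^1}+h^{1/2})\|v\|_1.\tag{5.11}$$

*Proof.* We have $|\Phi(x)|\le h^{-1/2}|x|^2$ and $|\nabla^2\Phi|\le Ch^{-1/2}$. Together with (5.2), these give (5.10).

Next, $|F_\delta|\le C\min\{1,|d_\delta|^2/h\}$. Under (5.4) it follows that $\|F_c\|_{L^\infty}\le C$ and $\|F_c\|_{L^1}\le C\Lambda h^{4/5}$. Hence $\|F_c\|_{L^{4/3}}\le C\Lambda^{3/4}h^{3/5}\le h^{1/2}$.

The expression in (5.11) equals

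$$\int_{\mathcal M}(F-F_c)\cdot(g_v-Jv(Y))-\int_{\mathcal M}F_c\cdot Jv(Y).$$

By (2.5) and (5.6), the second integral, the first integral over $\mathcal M\setminus\mathcal B$, and $\int_{\mathcal B}|Jv(Y)|$ all satisfy the required bound. It remains to estimate $\int_{\mathcal B}|F-F_c|\,|g_v|$. We split

$$F-F_c=\frac1L\sum_\delta(F-F_\delta)+\frac1L\sum_\delta R_\delta^*F_\delta.$$

*Step 1: The first sum.* The function $F-F_\delta$ is bounded and vanishes where $|d_\delta|>2h^{1/2}$. By (3.4), the triangles on which $e$ oscillates by more than $h^{1/2}$ have total area at most $Ch\|\nabla_se\|_{L^2}^2\le C\Lambda h^2$. They contribute at most $C\Lambda h^{3/2}\|v\|_1\le h^{1/2}\|v\|_1$.

Let $\mathcal N$ be the rest of the set $\{|d_\delta|\le2h^{1/2}\}$. For $s\in\mathcal N$, the markers of $s$ lie within $Ch^{1/2}$ of $Y'(s)$, where $Y'=X(t)+R_\delta e$. The displacement $R_\delta e$ is admissible, because

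$$\|R_\delta e\|_{W^{1,\infty}}\le C\delta^{-1}\|e\|_{H^1}\le C\Lambda^{1/2}h^{1/20}.$$

Now (5.5) with $\ell=Ch^{1/2}$ and (2.5) give $\|g_v\|_{L^2(\mathcal N)}\le C\|v\|_1$. Therefore, uniformly in $\delta$,

$$\int_{\mathcal B\cap\mathcal N}|g_v|\le C|\mathcal B|^{1/2}\|v\|_1\le C\|e\|_{H^1}\|v\|_1.$$

*Step 2: The second sum.* By (5.2) and the Cauchy–Schwarz inequality with weight $|s-s'|$,

$$|R_\delta^*F_\delta(s)|\le\frac{C}{h\delta^2}\Big(\int_{B(s,2\delta)}|\nabla_se|\Big)^2\le\frac Ch\int_{B(s,2\delta)}\frac{|s-s'|}{\delta}\,|\nabla_se(s')|^2\,ds'.$$

For fixed $s'$, the sum of $|s-s'|/\delta$ over dyadic $\delta\ge|s-s'|/2$ is at most $4$. Hence

$$\frac1L\sum_\delta|R_\delta^*F_\delta|\le\frac{C\|\nabla_se\|_{L^2}^2}{Lh}\le\frac{C\Lambda}{L}.$$

The second sum thus contributes at most

$$C\Lambda L^{-1}|\mathcal B|\,\|g_v\|_{L^\infty}\le C\Lambda^2L^{-1}h^{1/2}\|v\|_1.$$

For small $h$ we have $L\ge\Lambda^2$, and (5.11) follows. ∎

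## 6. Global error estimate

**Theorem 2.** *Assume A.1 and A.2. There are positive constants $h_0$, $c_0$ and $C$ with the following property. Let $h\le h_0$. Let $\tau\le h$ if $\iota=1$, and $\tau\le c_0h^2$ if $\iota=0$. Then the solution of (3.5)–(3.6) satisfies*

$$\max_{t^n\le T}\Big(\|u(t^n)-Ju_h^n\|_{L^2(\Omega)}+\|X(t^n)-X_h^n\|_{H^1(\mathcal M)}\Big)\le Ch^{1/2}.$$

The proof is by induction and uses two more lemmas. We may assume $\tau\le h$ in both cases. Set

$$e^n=X_h^n-IX(t^n),\quad Y^n=X(t^n)+\mathcal Te^n,\quad U^n=U[t^n,\mathcal Te^n],\quad w^n=u_h^n-\Pi U^{n-1},$$

with $U^{-1}=U^0$. Note that $D\cdot w^n=0$. With $q^n=\nabla_sX_h^n$ and $a^n=\nabla_sX(t^n)$, define

$$\mathcal W^n=\int_{\mathcal M}W_h(q^n|a^n),\qquad E^n=\tfrac12\|w^n\|_0^2+\tfrac{\mu\tau}4\|w^n\|_1^2+\mathcal W^n+\|e^n\|_{L^2}^2-\mathcal G(t^n,e^n)+h.$$

By A.2 and (5.10), for small $h$ and whatever the size of $e^n$,

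$$\|w^n\|_0^2+\|e^n\|_{H^1}^2+\|q^n-a^n\|_{L^2}^2+h\le CE^n.\tag{6.1}$$

Let $t^{n+1}\le T$. The induction hypothesis is

$$\|w^m\|_0^2+\|e^m\|_{H^1}^2\le\Lambda h\qquad\text{for }0\le m\le n.\tag{6.2}$$

It ensures that $U^n$, and hence $E^{n+1}$, are defined. Put $\bar E=\max_{m\le n+1}E^m$. By (3.6) and (5.8), for $m\le n$,

$$e^{m+1}-e^m=\tau(g^m+\xi^m),\qquad g^m=I[Jw^{m+1}(X_h^m)],\qquad\|\xi^m\|_{H^1}\le C\bar E^{1/2}.\tag{6.3}$$

Below, $F$ and $F_c$ are evaluated at $(t^n,e^n)$, and we abbreviate $w=w^{n+1}$ and $g=g^n$.

**Lemma 6.** *Assume (6.2). For $D\cdot v=0$, the residual*

$$\mathcal R(v)=\Big(\Pi\frac{U^n-U^{n-1}}{\tau}+N_h(\Pi U^{n-1},\Pi U^{n-1+\iota})-\mu\Delta_h\Pi U^n-\Pi f(t^n),\,v\Big)_h-\int_{\mathcal M}F\cdot Jv(Y^n)$$

*satisfies $|\mathcal R(v)|\le C\bar E^{1/2}\|v\|_1+C(\|w^n\|_1+\mathbf 1_{n=0})\|v\|_0$.*

*Proof.* Let $n\ge1$. Write $\tau^{-1}(U^n-U^{n-1})=\psi+\partial_tu(t^n)+R$, where $R$ is as in (4.5) with $d=\mathcal Te^{n-1}$. By (4.4), Lemma 3, (6.3) and (5.7),

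$$\|\Pi\psi\|_0\le C\tau^{-1}\|e^n-e^{n-1}\|_{L^{3/2}}\le C(\|w^n\|_1+\bar E^{1/2}).$$

Apply Lemma 1(iii) to the remaining terms. By (4.2), up to an error $Ch^{1/2}\|v\|_1$ they equal

$$(F_h,Jv)-\int_{\mathcal M}F\cdot Jv(Y^n)+\big(R+U^{n-1}\cdot\nabla U^{n-1+\iota}-(u\cdot\nabla u)(t^n),\,Jv\big).$$

By (4.2), the difference of the convective terms is the divergence of a tensor with $L^2$ norm at most $C\bar E^{1/2}$. Estimates (4.3) and (4.5) handle the other terms.

For $n=0$ the difference quotient vanishes. The same argument applies with $\psi=0$ and $R=-\partial_tu(0)$, which contributes $C\|v\|_0$. ∎

**Lemma 7.** *Assume (6.2). Then*

$$\begin{aligned}\mathcal W^{n+1}-\mathcal W^n\le{}&\tau\int_{\mathcal M}\big(\Sigma_h(q^{n+\iota}):\nabla_sg+F\cdot g\big)\\&+C\tau(\bar E+h^{1/2}\|w\|_1)+C(1-\iota)\Lambda\tau^2h^{-2}\|w\|_1^2.\end{aligned}$$

*Proof.* Put $\dot q=q^{n+1}-q^n$ and $\dot a=a^{n+1}-a^n$, so that $|\dot a|\le C\tau$. Convexity and the Lipschitz bound on $\Sigma_h$ give

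$$W_h(q^{n+1})-W_h(q^n)\le\Sigma_h(q^{n+\iota}):\dot q+C(1-\iota)|\dot q|^2,\qquad W_h(a^{n+1})-W_h(a^n)\ge\Sigma_h(a^n):\dot a.$$

With $S=\Sigma_h(q^{n+\iota})-\Sigma_h(a^n)$, the increment of $W_h(q|a)$ is therefore at most

$$S:(\dot q-\dot a)+\Big\{S:\dot a-(\Sigma_h(a^{n+1})-\Sigma_h(a^n)):(q^{n+1}-a^{n+1})\Big\}+C(1-\iota)|\dot q|^2.$$

By A.2 and the symmetry of the Hessian, the braces equal

$$\partial_q^2W_h(a^n)\dot a:(\dot a-(1-\iota)\dot q)+O\big(\tau|q^{n+\iota}-a^n|^2+\tau^2|q^{n+1}-a^{n+1}|\big).$$

By (6.3), $\|\dot q-\dot a-\tau\nabla_sg\|_{L^2}\le C\tau\bar E^{1/2}$. Also $\|S\|_{L^2}\le C\bar E^{1/2}$ and $\tau\le C\bar E$. Integration gives

$$\mathcal W^{n+1}-\mathcal W^n\le\tau\int_{\mathcal M}S:\nabla_sg+C\tau\bar E+C(1-\iota)\tau^2\|\nabla_sg\|_{L^2}^2.$$

By (2.1) and A.2, $-\int_{\mathcal M}\Sigma_h(a^n):\nabla_sg=\int_{\mathcal M}F\cdot g+O(h^2\|\nabla_sg\|_{L^2})$. The claim follows from (5.7) and $\Lambda h\le1$. ∎

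*Proof of Theorem 2.* Assume (6.2) and test (3.5) with $\tau w$. This gives

$$\begin{aligned}&\tfrac12\|w\|_0^2-\tfrac12\|w^n\|_0^2+\tfrac12\|w-w^n\|_0^2+\mu\tau|w|_1^2\\&\qquad=-\tau\int_{\mathcal M}\big(\Sigma_h(q^{n+\iota}):\nabla_sg+F\cdot Jw(Y^n)\big)-\tau\mathcal R(w)-\tau(T_1+T_2),\end{aligned}\tag{6.4}$$

where $T_1=(N_h(w^n,\Pi U^{n-1+\iota}),w)_h$ and $T_2=(N_h(u_h^n,w^{n+\iota}),w)_h$.

Summation by parts and (4.2) give $|T_1|\le C\|w^n\|_0\|w\|_1$. If $\iota=1$, then $T_2=0$. If $\iota=0$, skew-symmetry gives $T_2=(N_h(u_h^n,w),w-w^n)_h$. Since $\max|u_h^n|\le C+h^{-3/2}\|w^n\|_0\le C\Lambda^{1/2}h^{-1}$, formula (3.1) yields

$$\tau|T_2|\le\tfrac12\|w-w^n\|_0^2+C(1-\iota)\Lambda\tau^2h^{-2}|w|_1^2.$$

Next, (6.3), (5.7) and $\tau\le h$ give

$$h^{-1/2}\|e^{n+1}-e^n\|_{L^2}^2\le C\tau(\Lambda h^{1/2}\|w\|_1^2+\bar E).$$

By the embedding $H^1(\mathcal M)\subset L^4(\mathcal M)$ and Lemmas 4 and 5,

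$$\Big|\int_{\mathcal M}e^n\cdot g\Big|\le\|e^n\|_{L^3}\|g\|_{L^{3/2}}\le C\bar E^{1/2}\|w\|_1,\qquad\Big|\int_{\mathcal M}F_c\cdot\xi^n\Big|\le C\bar E.$$

With (5.10), the increment of $\|e\|_{L^2}^2-\mathcal G$ from step $n$ to step $n+1$ is therefore at most

$$-\tau\int_{\mathcal M}F_c\cdot g+C\tau\big(\bar E+\bar E^{1/2}\|w\|_1+\Lambda h^{1/2}\|w\|_1^2\big).\tag{6.5}$$

Add (6.4), (6.5) and the estimate of Lemma 7. The terms containing $\Sigma_h(q^{n+\iota})$ cancel. The remaining force terms are exactly those in (5.11). Using Lemma 6 and $\|w\|_0^2\le C\bar E$, we obtain

$$\begin{aligned}E^{n+1}-E^n+\tfrac{3\mu\tau}4\|w\|_1^2+\tfrac{\mu\tau}4\big(\|w\|_1^2-\|w^n\|_1^2\big)\le{}&\tfrac{\mu\tau}2\big(\|w\|_1^2-\|w^n\|_1^2\big)+C\tau(\bar E+\mathbf 1_{n=0})\\&+C\tau\bar E^{1/2}(\|w\|_1+\|w^n\|_1)\\&+C\Lambda\tau\big(h^{1/2}+(1-\iota)\tau h^{-2}\big)\|w\|_1^2.\end{aligned}$$

After the terms containing $\mu$ are collected, the left side contains $\frac{\mu\tau}2\|w\|_1^2+\frac{\mu\tau}4\|w^n\|_1^2$. Choose $h_0$ and $c_0$, depending on $\Lambda$, so that the last term is at most $\frac{\mu\tau}4\|w\|_1^2$. Young's inequality then gives

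$$E^{n+1}\le E^n+C\tau\max_{m\le n+1}E^m+C\tau\mathbf 1_{n=0}.\tag{6.6}$$

Initially $e^0=0$ and $\mathcal W^0\le Ch^2$. By (4.2), $\|w^0\|_0\le Ch$ and $\|w^0\|_1\le C$. Thus $E^0\le Ch$, and (6.2) holds for $n=0$.

Inequality (6.6) also holds at all earlier steps. The discrete Gronwall lemma and (6.1) give

$$\|w^{n+1}\|_0^2+\|e^{n+1}\|_{H^1}^2\le C_1h,$$

with $C_1$ independent of $\Lambda$ and $n$. Choosing $\Lambda=\max(1,C_1)$ closes the induction.

Finally, Lemma 1 and (4.2) give

$$\|u(t^n)-Ju_h^n\|_{L^2}\le\|u(t^n)-U^{n-1}\|_{L^2}+\|U^{n-1}-J\Pi U^{n-1}\|_{L^2}+C\|w^n\|_0\le Ch^{1/2},$$

and $\|X(t^n)-X_h^n\|_{H^1}\le\|e^n\|_{H^1}+Ch\le Ch^{1/2}$. ∎

## 7. Conclusions

The fully discrete IB method converges for a closed elastic membrane in a three-dimensional Navier–Stokes fluid, for as long as the exact solution remains piecewise smooth. The argument needs no pointwise control of the computed surface.

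The existence of the smooth solution is assumed, and the analysis is limited to periodic domains and convex membrane energies. We do not claim that the order $1/2$, or the restriction $\tau\le c_0h^2$ for explicit forces, is optimal. Because Lemma 5 gains only a logarithm, the threshold $h_0$ produced by the proof is very small. First-order estimates in three dimensions and membranes with bending resistance are not addressed here.

## References

1. E. Acerbi and N. Fusco, Semicontinuity problems in the calculus of variations, *Arch. Rational Mech. Anal.* 86 (1984).
2. D. Boffi, L. Gastaldi and L. Heltai, Numerical stability of the finite element immersed boundary method, *Math. Models Methods Appl. Sci.* 17 (2007).
3. G. Dziuk, Finite elements for the Beltrami operator on arbitrary surfaces, Lecture Notes in Math. 1357, Springer, 1988.
4. J. Fischer and S. Hensel, Weak–strong uniqueness for the Navier–Stokes equation for two fluids with surface tension, *Arch. Ration. Mech. Anal.* 236 (2020).
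5. E. García-Juárez, P.-C. Kuo, Y. Mori and R. M. Strain, Well-posedness of the 3D Peskin problem, arXiv:2301.12153.
6. P. Houston and T. P. Wihler, Discontinuous Galerkin methods for problems with Dirac delta source, *ESAIM Math. Model. Numer. Anal.* 46 (2012).
7. Y. Liu and Y. Mori, $L^p$ convergence of the immersed boundary method for stationary Stokes problems, *SIAM J. Numer. Anal.* 52 (2014).
8. R. Masri, B. Shen and B. Riviere, Discontinuous Galerkin approximations to elliptic and parabolic problems with a Dirac line source, arXiv:2207.08421.
9. A. X. Milewski and C. S. Peskin, Convergence of the immersed boundary method for an elastically bound particle immersed in a 2D Navier–Stokes fluid, arXiv:2510.06586.
10. Y. Mori, Convergence proof of the velocity field for a Stokes flow immersed boundary method, *Comm. Pure Appl. Math.* 61 (2008).
11. E. P. Newren, A. L. Fogelson, R. D. Guy and R. M. Kirby, Unconditionally stable discretizations of the immersed boundary equations, *J. Comput. Phys.* 222 (2007).
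12. C. S. Peskin, Flow patterns around heart valves: a numerical method, *J. Comput. Phys.* 10 (1972).
13. C. S. Peskin, The immersed boundary method, *Acta Numer.* 11 (2002).
14. N. Saito and Y. Sugitani, Analysis of the immersed boundary method for a finite element Stokes problem, *Numer. Methods Partial Differential Equations* 35 (2019).
15. R. Scott, Finite element convergence for singular data, *Numer. Math.* 21 (1973).
16. J. Tong, Regularized Stokes immersed boundary problems in two dimensions: well-posedness, singular limit, and error estimates, *Comm. Pure Appl. Math.* 74 (2021).
17. J. Tong and D. Wei, The immersed boundary problem in 2-D: the Navier–Stokes case, arXiv:2511.16189.
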